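\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\e}{\mathfrak e}
\newcommand{\s}{\mathfrak s}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\far}{\mathrm{far}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The sharp threshold for nonlinear stability of extremal\\
Reissner--Nordstr\"om black holes under charged scalar perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
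We study the spherically symmetric Einstein--Maxwell--charged scalar field system near an extremal Reissner--Nordstr\"om black hole of mass $M$. If the coupling constant $\e$ satisfies $0<|\e|M<\sqrt3/4$, we prove that the black hole is asymptotically stable in codimension one, and that the Ricci curvature of the resulting spacetimes is generically unbounded along the event horizon. The constant $\sqrt3/4$ is sharp. If $|\e|M>\sqrt3/4$ and $|\e|M\ne1/2$, then for a generic small scalar perturbation no choice of the initial mass keeps the metric close to extremal Reissner--Nordstr\"om, even in $C^0$. This nonlinear instability occurs in the absence of growing modes. It is driven by the late-time tail generated at null infinity, which is superradiant.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and the main results}

The subject of this paper is the Einstein--Maxwell--charged scalar field system, whose action is
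\begin{equation}\label{eq:action}
\int\big(R-F_{\alpha\beta}F^{\alpha\beta}-2g^{\alpha\beta}D_\alpha\phi\,(D_\beta\phi)^*\big)\,d\mathrm{vol}_g,\qquad F=dA,\quad D=d+i\e A.
\end{equation}
Here $\phi$ is a massless complex scalar field, $\e$ is the coupling constant, and $*$ denotes complex conjugation. We consider spherically symmetric solutions near an extremal Reissner--Nordstr\"om black hole of mass $M$. This is the model in which Kehle and Unger showed that extremal black holes can form in gravitational collapse \cite{KU22}. It is also the usual spherically symmetric substitute for perturbations of extremal Kerr, because it combines a degenerate horizon with superradiance.

Extremality is a codimension-one condition on the black hole parameters, so the most one can expect is stability after tuning one parameter of the data. Statements of this kind are conjectured in \cite{DHRT,KU24,Daf25}. The main known obstacle is the Aretakis instability \cite{Are11}: for a linear neutral field, the derivative $Y\phi=\partial_r\phi$ transverse to the event horizon $\mathcal H^+$ does not decay. Small solutions of semilinear equations with null structure nevertheless exist globally \cite{AAG20}. For the Einstein equations with a neutral field, Angelopoulos, Kehle, and Unger proved the following.

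\begin{thm}[\cite{AKU24,AKU26}]\label{thm:AKU}
If $\e=0$, extremal Reissner--Nordstr\"om is asymptotically stable in codimension one in spherical symmetry. The nearby data that converge to it form a $C^1$ hypersurface, which is the local threshold of black hole formation.
\end{thm}

A charged field decays more slowly and has a stronger horizon instability. The relevant exponent is
\begin{equation}\label{eq:h}
h=h(\e M)\doteq\tfrac12+\Re\sqrt{\tfrac14-\e^2M^2}\in[\tfrac12,1).
\end{equation}
For $|\e|M\neq1/2$, linear fields decay like $t^{-2h}$ at fixed radius and like $v^{-h}$ along $\mathcal H^+$, while $D_Y\phi$ grows like $v^{1-h}$. These rates were predicted in \cite{HP98,Zim17} and proved by Gajic \cite{Gaj26a,Gaj26b}. With this growth in mind, Angelopoulos and Unger \cite{AU25} gave a proof of global existence for neutral semilinear waves that does not need $Y\phi$ to be bounded, and they named nonlinear charged fields as one of its intended applications. The closest nonlinear theorem for charged fields that we know of is due to Van de Moortel \cite{VdM22}. It treats small coupling on a fixed subextremal metric. Numerical studies of the full system \cite{GP26} (at $\e M\approx0.6$) and of its five-dimensional analogue \cite{MGM26} have suggested that the picture of Theorem \ref{thm:AKU} persists.

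We show that the answer depends on the coupling, and we find the value at which it changes.

\begin{thm}[Stability]\label{thm:rough1}
Let $0<|\e|M<\sqrt3/4$. For every small spherically symmetric scalar perturbation of extremal Reissner--Nordstr\"om, the initial mass can be chosen so that the solution of \eqref{eq:action} contains a black hole whose exterior stays close to, and converges to, an extremal Reissner--Nordstr\"om exterior. For generic perturbations, $\mathrm{Ric}(Y,Y)$ is unbounded along $\mathcal H^+$, with growth rate $v^{2-2h}$.
\end{thm}

\begin{thm}[Instability]\label{thm:rough2}
Let $|\e|M>\sqrt3/4$ and $|\e|M\ne1/2$. Fix a generic profile $\chi$, which may be smooth and compactly supported, and fix an arbitrarily large $K$. If $\ve$ is small, then for \underline{every} initial mass near $M$, the solution with scalar field data $\ve\chi$ fails to stay within $C^0$ distance $K$ of extremal Reissner--Nordstr\"om up to a time of order $\ve^{-2/(3-4h)}$.
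\end{thm}

The precise statements are Theorems \ref{thm:stab} and \ref{thm:instab}. Together they show that codimension-one stability holds below $|\e|M=\sqrt3/4$ and fails above it. This threshold is smaller than the value $1/2$ at which the linear theory changes character.

\subsection{Overview of the proof}

\subsubsection{The origin of the threshold}

Let $M=1$, let $\varpi$ be the renormalized Hawking mass, let $Q$ be the charge, and put $m=\varpi-Q$. Along outgoing light rays near the horizon, $y=r-Q$ and $m$ satisfy approximately
\begin{equation}\label{eq:heur}
\partial_vy=y^2-2m,\qquad\partial_vm=\tfrac12|D_v\phi|^2.
\end{equation}
The extremal geometry corresponds to $m=0$. It survives if $v|m|$ is integrable, and it is destroyed if $v^2|m|$ becomes large, whatever the sign of $m$.

A charged field has two tails. One is generated at the horizon and oscillates at the frequency $\e$ of the horizon. The other is generated at null infinity and has frequency zero. As Gajic observed \cite{Gaj26b}, it is the second that dominates the tangential derivative on $\mathcal H^+$, so that $|D_v\phi|\sim\ve v^{-2h}$. To leading order this tail removes charge from the black hole without removing mass. It increases $m$ by $\ve^2v^{1-4h}$ between times $v$ and $2v$, and a change of the initial mass cannot compensate for this. The increase is negligible compared to $v^{-2}$ exactly when $h>3/4$, that is, when $|\e|<\sqrt3/4$.

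\subsubsection{The main estimates}

To reach this threshold we need the sharp linear decay rate in the nonlinear problem. In place of the weighted energy hierarchies of \cite{AKU24,AU25}, we use a pointwise bound for the fundamental solution on extremal Reissner--Nordstr\"om (Section \ref{sec:linear}). In double null coordinates the principal part of the wave operator does not depend on the metric, so no derivatives are lost. In keeping with the principle of \cite{AU25}, the stability proof uses only upper bounds, which allow $D_Y\phi$ to grow.

In Section \ref{sec:main} we prove one nonlinear estimate that serves for both theorems. In a suitable electromagnetic gauge, the errors in the wave equation are controlled by $\int v|m|\,dv$ through Gr\"onwall's inequality in logarithmic time. This integral only needs to be bounded, not small.

Theorem \ref{thm:rough1} then follows by shooting, a method used for black holes in \cite{DHRT,AKU24}. For Theorem \ref{thm:rough2} we must justify the second equation of \eqref{eq:heur}, with the linear tail on the right, after the geometry near the horizon has changed by a large factor. The waves produced by this change have frequency close to $\e$, and Plancherel's theorem shows that they hardly affect $m$.

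\subsection{Comments on the scope of the results}

Codimension one is meant as in \cite{DHRT,AKU24}: one parameter is tuned. We do not prove that the tuned value is unique or depends regularly on the data. The two values $|\e|M=\sqrt3/4$ and $|\e|M=1/2$, at which logarithms appear, are not treated.

Theorem \ref{thm:rough2} rules out orbital stability, but it does not identify the final state. In particular, it does not exclude a return to extremality after a large excursion. Its time scale is sharp (Remark \ref{rk:time}). It is also long, so the theorem does not conflict with simulations over a bounded time interval.

Mode stability and the linear decay rates were first proved in \cite{Gaj26a,Gaj26b}. We need the linear theory in a different form, and we derive it from classical facts about ordinary differential equations.

\section{Preliminaries}

\subsection{The equations in double null gauge}

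Write $g=-\Omega^2du\,dv+r^2g_{S^2}$, $F=\frac{\Omega^2Q}{2r^2}du\wedge dv$, and $\psi\doteq r\phi$. Set
\[
\nu\doteq\partial_ur,\quad\lambda\doteq\partial_vr,\quad\kappa\doteq-\frac{\Omega^2}{4\nu},\quad\gamma\doteq\frac{\Omega^2}{4\lambda},\quad 1-\mu\doteq-\frac{4\lambda\nu}{\Omega^2}\doteq1-\frac{2\varpi}r+\frac{Q^2}{r^2}.
\]
We use $\gamma$ only where $\lambda>0$. The field equations (see \cite{Kom13,KU22}) give
\begin{gather}
\partial_u\lambda=\partial_v\nu=-\frac{\Omega^2}{2r^2}\Big(\varpi-\frac{Q^2}r\Big),\qquad\partial_u(r\lambda)=\kappa\nu\Big(1-\frac{Q^2}{r^2}\Big),\label{eq:r}\\
\partial_u\log\kappa=\frac r\nu|D_u\phi|^2,\qquad\partial_v\log\gamma=\frac r\lambda|D_v\phi|^2,\label{eq:Ray}\\
\partial_uQ=-\e\Im\big(\psi(D_u\psi)^*\big),\qquad\partial_vQ=\e\Im\big(\psi(D_v\psi)^*\big),\label{eq:Q}\\
\partial_u\varpi=\frac{(1-\mu)r^2}{2\nu}|D_u\phi|^2+\frac Qr\partial_uQ,\qquad\partial_v\varpi=\frac{r^2}{2\kappa}|D_v\phi|^2+\frac Qr\partial_vQ,\label{eq:mass}\\
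D_vD_u\psi=-\V\psi,\qquad D_uD_v\psi=-\V^*\psi,\qquad\V\doteq\frac{\Omega^2}{4r^2}\Big(\frac{2\varpi}r-\frac{2Q^2}{r^2}+i\e Q\Big).\label{eq:wave}
\end{gather}
Besides local well-posedness and Cauchy stability, we use Kommemi's extension principle \cite{Kom13}. It states that if a characteristic rectangle minus its future vertex lies in the maximal development and has finite volume, and $r$ is bounded above and away from zero on it, then the vertex lies in the development.

\subsection{Initial data and the normalized gauge}

By scaling and the discrete symmetries, we take the initial charge to be $1$ and $\e>0$. Fix $0<r_0<1<\Lambda$. Data are posed on the two future null cones of a sphere of radius $\Lambda$. Along the ingoing cone $r$ decreases to $r_0$, and along the outgoing cone it increases to infinity. A \emph{data set} is a pair $(\mathring\phi,\alpha)$, where $\alpha\in\mathbb R$ and $\mathring\phi:[r_0,\infty)\to\mathbb C$ is continuous, and smooth on $[r_0,\Lambda]$ and on $[\Lambda,\infty)$. We require that $Q=1$ and $\varpi=1+\alpha$ on the sphere, and that $\phi=\mathring\phi(r)$ on the cones in a gauge in which the pullback of $A$ vanishes. The norm of the data is
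\[
\|\mathring\phi\|\doteq|\mathring\phi(\Lambda)|+\sup r^2|\partial_r(r\mathring\phi)|.
\]
If $\|\mathring\phi\|$ and $\alpha$ are small, \eqref{eq:Ray}--\eqref{eq:mass} determine the remaining data, with $1-\mu>0$ on the outgoing cone. By Raychaudhuri's equation, $\nu<0$ throughout the development.

As in \cite{AKU24}, we use the curve $\Gamma\doteq\{r=\Lambda\}$ to fix the gauge. As long as it is timelike, we require
\[
u=v\quad\text{and}\quad\kappa=1\quad\text{on }\Gamma,
\]
with $u=v=1$ on the initial sphere. Then $\lambda=-\nu=1-\mu$ and $\gamma=1$ on $\Gamma$. We say that $\D_T$ \emph{exists} if the development contains the timelike segment of $\Gamma$ with $1\le u\le T$. The past of this segment is $\D_T\doteq[1,T]^2$. We put $\D_\infty\doteq[1,\infty)^2$. We call $\{u\ge v\}$ the \emph{near region} and $\{u\le v\}$ the \emph{far region}. Let $D_\flat$ denote $D_u$ in the near region and $D_v$ in the far region. Finally, set
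\[
Q_\Gamma(\tau)\doteq Q(\tau,\tau),\qquad\varpi_\Gamma(\tau)\doteq\varpi(\tau,\tau),\qquad m(\tau)\doteq\varpi_\Gamma(\tau)-Q_\Gamma(\tau).
\]

\subsection{The extremal background and the weights}

Let $t\doteq u+v$, $x\doteq v-u$, and $N_M(r)\doteq(1-M/r)^2$. In our gauge, extremal Reissner--Nordstr\"om with mass $M$ is given by
\[
\frac{d\bar r_M}{dx}=N_M(\bar r_M),\quad\bar r_M(0)=\Lambda,\qquad\bar\Omega_M^2=4N_M(\bar r_M),\qquad\bar A=\frac M{\bar r_M}\,dt.
\]
Bars denote background quantities, and we often omit the subscript $M$. The wave operator is
\[
\bar P\doteq\bar D_v\bar D_u+\bar\V=(\partial_t+ia)^2-\partial_x^2+V,\qquad a\doteq\frac{\e M}{\bar r},\quad V\doteq\frac{N_MN_M'}{\bar r}.
\]
We use the weights
\[
\tau\doteq\min(u,v),\quad\sigma\doteq\max(u,v),\quad z\doteq1+|x|,\quad\zeta\doteq\frac{\tau z}\sigma,\quad w\doteq\tau^{-h}\Big(\frac z\sigma\Big)^h=\tau^{-2h}\zeta^h,
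\]
where $h=h(\e M)$. Note that $1\le\zeta\sim\min(\tau,z)$, that $|\bar\V|\les z^{-2}$, and that $\bar\Omega^2\sim z^{-2}$ in the near region.

Throughout, $\e\notin\{\sqrt3/4,1/2\}$ is fixed and $h_0\doteq h(\e)$. We fix $\eta>0$ such that $20\eta$ is smaller than each nonzero number among $1-h_0$, $2h_0-1$, and $|4h_0-3|$. The mass $M$ will be so close to $1$ that the same holds for $h$. All constants may depend on $\e$, $r_0$, $\Lambda$, and $\eta$.

\section{Precise statement of the main theorems}

Genericity is expressed by two bounded linear functionals $I_\infty$ and $I_{\mathcal H}$ of the scalar field data, defined in \eqref{eq:I} below. Neither vanishes identically on $C_c^\infty((\Lambda,\infty))$, so each is nonzero on an open and dense set.

\begin{thm}\label{thm:stab}
Let $0<\e<\sqrt3/4$. There are $\ve_0,C>0$ with the following property. If $\|\mathring\phi\|\le\ve\le\ve_0$, then there exist $\alpha$ and $M$ with $|\alpha|+|M-1|\le C\ve^2$ such that the development of $(\mathring\phi,\alpha)$ satisfies:
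\begin{enumerate}
\item $\D_\infty$ exists. It is the past of a complete null infinity, and it is bounded by a regular, future complete event horizon $\mathcal H^+=\{u=\infty\}$.
\item With $h=h(\e M)$, we have on $\D_\infty$
\[
\Big|\frac{\Omega^2}{\bar\Omega_M^2}-1\Big|+|r-\bar r_M|+|\varpi-M|+|Q-M|\le C\ve^2\tau^{-\eta},\qquad|\psi|\le C\ve w,\qquad|D_u\psi|+|D_v\psi|\le C\ve\tau^{-2h}.
\]
On $\mathcal H^+$ we have $|\phi|\le C\ve v^{-h}$ and $|D_Y\phi|\le C\ve v^{1-h}$, where $Y\doteq\nu^{-1}\partial_u$.
\item Suppose that $\mathring\phi=\ve\chi$ with $I_{\mathcal H}[\chi]\ne0$, and that $\ve>0$ is small depending on $\chi$. Then
\[
\limsup_{v\to\infty}\,v^{2h-2}\,\mathrm{Ric}(Y,Y)\big|_{\mathcal H^+}>0.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:instab}
Let $\e>\sqrt3/4$ and $\e\ne1/2$. Let $\|\chi\|\le1$, $I_\infty[\chi]\ne0$, and $K\ge1$. There are $N,\ve_0>0$ with the following property. Let $0<\ve\le\ve_0$, $|\alpha|\le\ve_0$, and $T\doteq N\ve^{-2/(3-4h_0)}$. Then in the development of $(\ve\chi,\alpha)$, either $\D_T$ does not exist, or
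\[
\sup_{1\le v\le u\le T}\Big|\log\frac{\Omega^2}{\bar\Omega_1^2}\Big|>K.
\]
\end{thm}

Backgrounds of nearby masses have comparable $\bar\Omega^2$, so the choice of mass $1$ here is immaterial. The two alternatives are the ways in which superextremal and subextremal Reissner--Nordstr\"om, respectively, depart from the extremal solution.

\section{A priori estimates for the linear equation}\label{sec:linear}

Up to and including Proposition \ref{prop:G}, we rescale to $M=1$, so that the coupling becomes $q\doteq\e M\notin\{0,1/2\}$, and we write $r$ for $\bar r$. All estimates and limits are locally uniform in $q$ and $\Lambda$.

\subsection{The radial equation and mode stability}

A function $e^{-i\omega t}f(x)$ is annihilated by $\bar P$ if and only if
\begin{equation}\label{eq:ode}
f''+\big((\omega-a)^2-V\big)f=0.
\end{equation}
Put $\rho\doteq r-1$, $\tilde\omega\doteq\omega-q$, $j\doteq\omega+\tilde\omega$, and $k\doteq\omega\tilde\omega$. Then $x=\rho+2\log\rho-\rho^{-1}+\mathrm{const}$, and $\Phi\doteq\rho f/r$ solves
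\begin{equation}\label{eq:ode2}
\partial_\rho^2\Phi+\Pi^2\Phi=0,\qquad\Pi\doteq\omega+j\rho^{-1}+\tilde\omega\rho^{-2}.
\end{equation}
The Wronskian $[f_1,f_2]\doteq f_1f_2'-f_1'f_2$ equals the Wronskian of $\Phi_1$ and $\Phi_2$ in the variable $\rho$.

Let $U(\xi)=U(\xi;j,k)$ be the solution of $U''+(1+j\xi^{-1}+k\xi^{-2})^2U=0$ with
\[
U=e^{i\xi}(-2i\xi)^{ij}\big(1+O(\xi^{-1})\big)\quad\text{as }\xi\to\infty\text{ in closed subsectors of }-\pi<\arg\xi<2\pi.
\]
By the theory of irregular singular points \cite[Chapter 7]{Olv}, $U$ is holomorphic in $(\xi,j,k)$, and the expansion is locally uniform in $(j,k)$ and may be differentiated. The outgoing solutions of \eqref{eq:ode}, their Wronskian, and the resolvent kernel are
\[
f_+\doteq\frac r\rho U(\omega\rho),\qquad f_-\doteq rU(\tilde\omega/\rho),\qquad W\doteq[f_+,f_-],\qquad\hat G(\omega,x,x')\doteq\frac{f_-(x_<)f_+(x_>)}W,
\]
where $x_<$ and $x_>$ are the smaller and the larger of $x$ and $x'$. We take $\arg\omega,\arg\tilde\omega\in[0,\pi]$ when $\Im\omega\ge0$, and we continue analytically to
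\[
\mathcal S\doteq\{\omega:\Im\omega>-\vartheta\ell\},\qquad\ell\doteq\min(|\omega|,|\omega-q|),
\]
where $\vartheta>0$ will be small. The substitution $\rho\mapsto1/\rho$, $\omega\mapsto q-\omega^*$, followed by complex conjugation, preserves \eqref{eq:ode}. It exchanges $f_+$ with $f_-$ and the threshold $\omega=0$ with the threshold $\omega=q$. This is the symmetry of Couch and Torrence \cite{CT84}.

\begin{lem}\label{lem:mode}
If $\Im\omega\ge0$ and $\omega\ne0,q$, then $W\ne0$.
\end{lem}
\begin{proof}
Suppose that $f\ne0$ is a multiple of both $f_+$ and $f_-$. For real $\omega$, the constant $\Im(f^*f')$ is a positive multiple of $\omega$ and also of $-\tilde\omega$. This excludes real $\omega\notin[0,q]$.

In the remaining cases, $k^{1/2}\doteq\omega^{1/2}\tilde\omega^{1/2}$ has positive imaginary part. Continue $R\doteq\Phi/\rho$ to the ray $\rho=\tilde\omega^{1/2}\omega^{-1/2}y$, $y>0$. There $\omega\rho=k^{1/2}y$ and $\tilde\omega/\rho=k^{1/2}/y$, so $R$ decays exponentially at both ends. Equation \eqref{eq:ode2} becomes $(y^2R_y)_y+B^2R=0$ with $B\doteq j+k^{1/2}(y+y^{-1})$. Hence
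\[
\int_0^\infty y^2|R_y|^2\,dy=\int_0^\infty B^2|R|^2\,dy.
\]
We have $\Im B>0$. Since $j^2-4k=q^2$ is real, we also have $\Re j\,\Im j=4\Re k^{1/2}\,\Im k^{1/2}$. If $\Re j\ne0$, then $\Re B$, and hence $\Im B^2$, has the strict sign of $\Re j$ for all $y$. If $\Re j=0$, then $B^2<0$. Both cases contradict the identity.
\end{proof}

We will also use the following consequence of \eqref{eq:ode}. The functions $g_\pm\doteq f'\pm i(\omega-a)f$ satisfy $g_\pm'=\pm i(\omega-a)g_\pm+(V\mp ia')f$. Therefore, across a real interval $I$, the quantity $|f'|+|\omega-a||f|$ grows at most by the factor
\begin{equation}\label{eq:gron}
C\exp\Big(|\Im\omega||I|+C\int_Iz^{-2}|\omega-a|^{-1}dx\Big).
\end{equation}

\subsection{The threshold frequencies}

A dot denotes $\partial_\omega$. Let $J(\omega)\doteq[f_+,\dot f_+]|_{x=0}$.

\begin{lem}\label{lem:thr}
For small $\vartheta$, and $\omega\in\mathcal S$ with $\ell=|\omega|$ small, we have $|W|\sim\ell^{1-h}$ and
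\[
e^{-|\Im\omega||x|}|f_+|\les\begin{cases}\min(1,\ell z)^{1-h}&x\ge0\\ \ell^{1-h}&x\le0\end{cases},\qquad
e^{-|\Im\omega||x|}|f_-|\les\begin{cases}\min(\ell^{-1},z)^h&x\ge0\\1&x\le0\end{cases}.
\]
The $x$-derivatives obey the same bounds, with an extra factor $\ell+z^{-1}$ when $x\ge0$. The function $f_-$ is holomorphic, with these bounds, in a full disc around $\omega=0$. Moreover, $|J|\les1$, and $J(i\ell)$ has a nonzero limit as $\ell\to0$.
\end{lem}
\begin{proof}
\textsc{The bounds:} For $1\les\rho\les\ell^{-1}$ we have $\rho^2\Pi^2=q^2+O(\ell\rho+\rho^{-1})$. In the variable $\log\rho$, the vector $(\Phi,\rho\partial_\rho\Phi)$ therefore solves an integrable perturbation of a constant system with the distinct eigenvalues $\frac12\pm s$, where $s\doteq(\frac14-q^2)^{1/2}$. Its propagator from $\rho_1$ to $\rho_2$ is $O((\rho_2/\rho_1)^h)$ if $\rho_2\ge\rho_1$, and $O((\rho_2/\rho_1)^{1-h})$ if $\rho_2\le\rho_1$. We start from the asymptotics of $U$, which control $f_-$ for $\rho\les1$ and $f_+$ for $\rho\gtrsim\ell^{-1}$. We cross the intermediate range with this propagator and use \eqref{eq:gron} beyond it. This gives the stated bounds.

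\textsc{The Wronskian:} The function $U_0\doteq U(\,\cdot\,;-q,0)$ is the Whittaker function $W_{-iq,s}(-2i\xi)$. By its connection formula \cite[Chapter 7]{Olv}, as $\xi\to0$,
\begin{equation}\label{eq:Whit}
U_0=C_+(-2i\xi)^{\frac12+s}+C_-(-2i\xi)^{\frac12-s}+O(|\xi|^{2-h}),\qquad C_\pm\doteq\frac{\Gamma(\mp2s)}{\Gamma(\frac12\mp s+iq)}\ne0.
\end{equation}
We compare $\Phi_-$ with $\rho U_0(-q/\rho)$, and $\Phi_+$ with $U_0(\omega\rho)$. The first pair differ by $O(\ell)$ at $\rho=1$, and their coefficients $\rho^2\Pi^2$ differ by $O(\ell\rho)$. The second pair differ by $O(\ell)$ at $\rho=\ell^{-1}$, and their coefficients differ by $O(\rho^{-1})$. By Duhamel's formula, the two differences are $O(\ell\rho\cdot\rho^h)$ and $O(\rho^{-1}(\ell\rho)^{1-h})$. We evaluate the Wronskian at $\rho=\ell^{-1/2}$ and use \eqref{eq:Whit} to find
\[
W=2s\Big(C_-^2(4q\omega)^{\frac12-s}-C_+^2(4q\omega)^{\frac12+s}\Big)+O(\ell^{\frac32-h}).
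\]
If $q<1/2$, the first term dominates. If $q>1/2$, write $s=i\delta$ with $\delta>0$. The ratio of the moduli of the two terms is then
\[
\frac{\cosh\pi(q+\delta)}{\cosh\pi(q-\delta)}\,e^{2\delta\arg\omega},
\]
which is at least $1+c$ on $\mathcal S$ if $\vartheta$ is small. In both cases $|W|\sim\ell^{1-h}$.

\textsc{The function $J$:} Differentiating \eqref{eq:ode} in $\omega$ gives
\begin{equation}\label{eq:J}
[f_+,\dot f_+]'=-2(\omega-a)f_+^2.
\end{equation}
At $x=\ell^{-1}$ the bracket is $O(1)$ by Cauchy's estimate on a disc of radius $c\ell$, after decreasing $\vartheta$. Integrating \eqref{eq:J} down to $x=0$ gives $|J|\les1$. For $\omega=i\ell$ we instead integrate \eqref{eq:J} from infinity and substitute $\xi=\omega\rho$. By dominated convergence,
\[
J(i\ell)\to2\int_0^{i\infty}(1-q/\xi)U_0^2\,d\xi.
\]
The Wronskian $[U_0,\xi U_0']$ in the variable $\xi$ has derivative $-2(1-q/\xi)U_0^2$. By \eqref{eq:Whit}, the limit is therefore $-8is^2C_+C_-\ne0$.
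\end{proof}

Let $X\doteq\max(z,z')$ and $X_0\doteq\min(z,z')$, where $z'=1+|x'|$.

\begin{lem}\label{lem:res}
For small $\vartheta$, the kernel $\hat G$ is holomorphic on $\mathcal S$, and
\begin{equation}\label{eq:res}
|\hat G|\les\ell^{-1}\min(1,\ell X)^{1-h}\min(1,\ell X_0)^h\,e^{|\Im\omega|(|x|+|x'|)}.
\end{equation}
For real $\omega$ and $x,x'\le0$, we have
\begin{equation}\label{eq:resK}
|(\omega-q)\hat G|\les1.
\end{equation}
If $\ell=|\omega|$ is small and $\ell X\le1$, then
\begin{equation}\label{eq:resdot}
\partial_\omega\hat G=JW^{-2}f_-(x)f_-(x')+O(X^{2-h}X_0^h).
\end{equation}
\end{lem}
\begin{proof}
Near the two thresholds, \eqref{eq:res} follows from Lemma \ref{lem:thr} and the symmetry. For $c\le\ell\le C$, it follows from Lemma \ref{lem:mode}, compactness, and \eqref{eq:gron}.

For large $|\omega|$ we renormalize $f_\pm$, which does not change $\hat G$. The functions $a$ and $V$ extend holomorphically to a thin sector around $[0,\infty)$, where $a=O(z^{-1})$ and $a',V=O(z^{-2})$. For small $\vartheta$, each $x\ge0$ is the vertex of a ray in this sector along which $\Im(\omega\,dx)\ge c|\omega||dx|$. Write $f_+=e^{i\Sigma}n$ with $\Sigma\doteq\int_0^x(\omega-a)$, so that $(e^{2i\Sigma}n')'=e^{2i\Sigma}(V+ia')n$. Since $f_+$ is the decaying solution on these rays, Volterra iteration from infinity gives $|n-1|+|n'|\les|\omega|^{-1}$ for $x\ge0$. The same holds for $f_-$ on $x\le0$. Hence $|W|\sim|\omega|$, and $|f_\pm|\les e^{|\Im\omega||x|}$ for all $x$ by \eqref{eq:gron}. This proves \eqref{eq:res}.

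The bound \eqref{eq:resK} follows from \eqref{eq:res} away from $\omega=0$, and from Lemma \ref{lem:thr} near $\omega=0$.

For \eqref{eq:resdot}, put $g\doteq f_+/W$. Since $[g,f_-]=1$, we have the identity
\[
\dot g=-[g,\dot f_-]\,g+W^{-2}[f_+,\dot f_+]\,f_-.
\]
We insert it in $\partial_\omega\hat G=\dot f_-(x_<)g(x_>)+f_-(x_<)\dot g(x_>)$. By Cauchy's estimate on a disc of radius $c/X$, differentiating $f_-$ costs a factor $X$. The two terms containing $\dot f_-$ are thus $O(X\cdot X^{1-h}X_0^h)$. By \eqref{eq:J}, $W^{-2}([f_+,\dot f_+](x_>)-J)$ is $O(X^{2-2h})$ if $x_>\ge0$ and $O(X)$ if $x_>\le0$. In both cases its product with $f_-(x)f_-(x')$ is $O(X^{2-h}X_0^h)$.
\end{proof}

\subsection{The fundamental solution}

Let $G(p,p')$ be the forward solution of $\bar PG=\delta(u-u')\delta(v-v')$, where $p=(u,v)$ and $p'=(u',v')$. Primed weights refer to $p'$.

\begin{prop}\label{prop:G}
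Let $d\doteq\tau-\sigma'\ne0$ and $d_+\doteq\max(d,0)$. Then
\begin{equation}\label{eq:G}
|G(p,p')|\les\Big(\frac z{z+d_+}\Big)^h\Big(\frac{z'}{z'+d_+}\Big)^h\log\Big(2+\frac{X_0}{|d|}\Big).
\end{equation}
\end{prop}
\begin{proof}
\textsc{The case $d<0$:} The rectangle $[u',u]\times[v',v]$ then lies on one side of $\Gamma$, say the far side. On it, $|G|\le1+\iint C_0z^{-2}|G|$. Put $\mathsf x\doteq(u-u')(v-v')/(zz')$. One computes
\[
\partial_u\mathsf x\,\partial_v\mathsf x=\frac{\mathsf x(1-\mathsf x)}{z^2},\qquad\partial_u\partial_v\mathsf x=\frac{1-2\mathsf x}{z^2},\qquad1-\mathsf x=\frac{(1+v-u')(1+v'-u)}{zz'}\ge\frac{|d|}{X_0}.
\]
The corresponding integral equation is therefore solved by $\sum c_n\mathsf x^n$, where $c_0=1$ and $(n+1)^2c_{n+1}=(n^2+n+C_0)c_n$. Since $c_n=O(1/n)$, we obtain $|G|\les1+|\log(1-\mathsf x)|$, as required.

\textsc{The case $d>0$:} Volterra iteration shows that $G$ grows at most exponentially. Its Fourier--Laplace transform in $t-t'$ is thus $2\hat G$ for large $\Im\omega$. Since $t-t'-|x|-|x'|=2d$, the bound \eqref{eq:res} lets us move the contour of inversion to $\{\Im\omega=-\vartheta\ell/2\}$. We get
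\[
G=\frac1\pi\int e^{-2i\omega d}g(\omega)\,d\omega,\qquad g\doteq e^{-i\omega(|x|+|x'|)}\hat G.
\]
On the part of $\mathcal S$ below the real axis, $|g|\les\ell^{-1}\min(1,\ell X_0)^h$. Hence
\[
|G|\les\int_0^\infty e^{-\vartheta\ell d}\min(1,\ell X_0)^h\,\frac{d\ell}\ell\les\Big(\frac{X_0}{X_0+d}\Big)^h\log\Big(2+\frac{X_0}d\Big).
\]
This proves \eqref{eq:G} for $d\le CX$.

For $d\ge CX$, we replace the parts of the contour with $\ell<1/d$ by arcs of radius $1/d$ passing above the thresholds. On the new contour, $|\dot g|\les\ell^{2h-2}(zz')^h$. For $\ell X\le c$, this follows from \eqref{eq:res}, \eqref{eq:resdot}, and the symmetry. For $\ell X\ge c$, it follows from Cauchy's estimate on a disc of radius $c\ell$ in the lower half-plane. One integration by parts now gives $|G|\les(zz')^hd^{-2h}$.
\end{proof}

\subsection{Weighted pointwise estimates}

We return to general $M$, for which the thresholds are $\omega=0$ and $\omega=\e$. If $\bar P\psi=S$ on $\D_T$, then
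\begin{equation}\label{eq:rep}
\psi(p)=\int G(p,p')\,d\s(p'),\qquad d\s\doteq\psi(1,1)\delta_{(1,1)}+\bar D_u\psi\,du|_{v=1}+\bar D_v\psi\,dv|_{u=1}+S\,du\,dv.
\end{equation}
Suppose that $T=\infty$ and $\s$ is finite, and extend $\psi$ by zero. Then for $\Im\omega>0$,
\begin{equation}\label{eq:Lap}
\hat\psi(\omega,x)\doteq\int e^{i\omega t}\psi\,dt=2\int\hat G(\omega,x,x')e^{i\omega t'}d\s(p').
\end{equation}

\begin{prop}\label{prop:lin}
Let $\bar P\psi=S$ on $\D_T$. Suppose that for some function $E$,
\[
|\bar D_\flat\psi|\le E(\sigma)\sigma^{-1-h}\quad\text{on }\{\tau=1\},\qquad|S|\le E(\sigma)\Big(\frac\sigma\tau\Big)^\eta\frac w{z\sigma}.
\]
Then, with $H(\tau,\sigma')\doteq1+(\tau/|\tau-\sigma'|)^{(1+h)/2}$,
\[
\frac{|\psi|}w\les|\psi(1,1)|+\int_1^\sigma H(\tau,\sigma')E(\sigma')\frac{d\sigma'}{\sigma'}\les|\psi(1,1)|+\sup E+\int_1^\sigma E\,\frac{d\sigma'}{\sigma'}.
\]
\end{prop}
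\begin{proof}
We have $w/(z\sigma)=\tau^{-h}z^{h-1}\sigma^{-1-h}$ and $h+\eta<1$. Hence, at fixed $\sigma$,
\begin{equation}\label{eq:slice}
\int_1^\sigma|S|\,d\tau\les E(\sigma)\sigma^{-1-h}.
\end{equation}
By \eqref{eq:rep}, it suffices to show that $|G(p,p')|\les H(\tau,\sigma')w(p)\sigma'^h$ for $\sigma'\le\sigma$. We apply \eqref{eq:G} in three ranges.

If $\sigma'\le\tau/2$, then $d\sim\tau$, $z+d\sim\sigma$, and $z'\le\sigma'$, so $|G|\les w\sigma'^h$. If $\sigma'\ge2\tau$, then $|G|\les1$ and $w\sim\tau^{-h}$. If $\tau/2\le\sigma'\le2\tau$, then $z/(z+d_+)\les(z/\sigma)(\tau/|d|)$, where we use $|d|\le z$ when $d<0$. In this last range the logarithm is $O((\tau/|d|)^{(1-h)/2})$.

For the point mass, $H(\tau,1)\les1$ when $\tau\ge2$. When $\tau\le2$, we have $w\sim1$, and $G$ is bounded by Volterra iteration because $\iint z^{-2}\les1$ on the past of $p$.
\end{proof}

\begin{lem}\label{lem:transport}
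Let $\psi$ solve \eqref{eq:wave}, for any real connection and any potential with $|\V|\les z^{-2}$. Suppose that $|\psi|\le\mathcal Aw$ on $\D_T$ and $|D_\flat\psi|\le\mathcal A\sigma^{-2}$ on $\{\tau=1\}$. Then on $\D_T$,
\[
|D_\flat\psi|\les\mathcal Aw\zeta z^{-2},\qquad|D_u\psi|+|D_v\psi|\les\mathcal A\tau^{-2h}.
\]
\end{lem}
\begin{proof}
In the near region, \eqref{eq:wave} gives
\[
|D_u\psi|\les\mathcal Au^{-2}+\mathcal Au^{-h}\int_1^vv'^{-h}(1+u-v')^{h-2}dv'.
\]
This is $O(\mathcal Av^{1-h}u^{-2})$ for $v\le u/2$ and $O(\mathcal Au^{-2h}z^{h-1})$ for $v\ge u/2$. The far region is symmetric. In particular, both derivatives are $O(\mathcal A\tau^{-2h})$ on $\Gamma$. We transport the remaining derivative from $\Gamma$, using $\int z^{-2}w\,dz\les\tau^{-2h}$.
\end{proof}

For a profile $\chi$, let $\psi_\chi$ be the solution of $\bar P\psi_\chi=0$ that equals $\exp(-i\e\int\bar A)\,\bar r\chi(\bar r)$ on the initial cones, where the integral starts at $(1,1)$. Let $\s_\chi$ be its measure in \eqref{eq:rep}. With $M=1$, we define
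\begin{equation}\label{eq:I}
I_\infty[\chi]\doteq\int f_-(x)|_{\omega=0}\,d\s_\chi,\qquad I_{\mathcal H}[\chi]\doteq\int e^{i\e t}f_+(x)|_{\omega=\e}\,d\s_\chi.
\end{equation}
The integrands are $O(z^h)$ and the density of $\s_\chi$ is $O(\|\chi\|z^{-2})$, so both functionals are bounded. For $\chi\in C_c^\infty((\Lambda,\infty))$, each has the form $\int n(r)\,d(r\chi)$. In the first case $n$ is unbounded, by \eqref{eq:Whit}, and in the second it oscillates at infinity. Since $n$ is not constant, neither functional vanishes identically on this space. The same integrals on the background of mass $M$ depend continuously on $M$.

\section{The main estimates}\label{sec:main}

\subsection{The bootstrap assumptions}

\begin{defn}
Let $K\ge1$. We say that the \emph{bootstrap assumptions} hold on $\D_T$, with constant $K$ and weight $\theta:[1,T]\to(0,\infty)$, if $\D_T$ exists,
\begin{align}
|\log(\Omega^2/\bar\Omega_1^2)|&\le K\qquad\text{in the near region},\label{eq:B1}\\
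\tau^2|m(\tau)|&\le\theta(\tau)\quad\text{for }1\le\tau\le T,\label{eq:B2}
\end{align}
and the weight satisfies $\theta(\tau')\le\theta(\tau)\max(\tau/\tau',\tau'/\tau)^\eta$ and $\sup\theta+\int_1^T\theta\,d\tau/\tau\le K$.
\end{defn}

Let $\|\mathring\phi\|\le\ve$. If $\e<1/2$, put $\ve_*\doteq\ve^2$. If $\e>1/2$, put $\ve_*\doteq\ve^{3/2}$ and assume that $T\le\ve^{-3}$. We compare the solution with the background of mass $M\doteq Q_\Gamma(T)$, and we set
\[
h\doteq h(\e M),\qquad\beta\doteq\ve_*\tau^{-\eta},\qquad\Theta\doteq\theta+\beta,\qquad\Theta_\far\doteq\theta/\tau+\beta,\qquad y\doteq r-Q_\Gamma(\tau).
\]
Functions of one variable are evaluated at $\tau$ unless indicated otherwise.

We also fix the electromagnetic gauge. Define a one-form $b$ by
\[
b\doteq\e\Big(\int_v^u(F_{uv}-\bar F_{uv})\,du'\Big)dv\quad\text{for }u\ge v,\qquad b\doteq-\e\Big(\int_u^v(F_{uv}-\bar F_{uv})\,dv'\Big)du\quad\text{for }u\le v.
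\]
It is Lipschitz and $db=\e(F-\bar F)$. After a $C^1$ gauge transformation that is trivial at $(1,1)$, we thus have $D=\bar D+ib$. In this gauge $D_\flat=\bar D_\flat$, and $\psi=\exp(-i\e\int\bar A)\,r\mathring\phi(r)$ on the initial cones. Since $\psi$ is $C^1$ across $\Gamma$, equation \eqref{eq:wave} becomes
\begin{equation}\label{eq:S}
\bar P\psi=S,\qquad S\doteq\begin{cases}-ib_vD_u\psi-(\V-\bar\V)\psi&u\ge v\\-ib_uD_v\psi-(\V-\bar\V)^*\psi&u\le v\end{cases}.
\end{equation}

\begin{prop}\label{prop:main}
Suppose that the bootstrap assumptions hold on $\D_T$, and that $\ve$ and $|\alpha|$ are small depending on $K$. Then the following estimates hold on $\D_T$, with constants depending on $K$:
\begin{gather}
|\psi|\les\ve w,\qquad|D_\flat\psi|\les\ve w\zeta z^{-2},\qquad|D_u\psi|+|D_v\psi|\les\ve\tau^{-2h},\label{eq:psi}\\
|Q_\Gamma'|+|m'|\les\ve^2\tau^{-4h}.\label{eq:flux}
\end{gather}
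In the near region, $r\ge r_0$ and
\begin{gather}
|\log\kappa|\les\beta\zeta^2\tau^{-2},\qquad y^2+|\lambda|\les\zeta^{-2},\qquad|r-\bar r|+|Q-M|+|\varpi-M|+|b|\les\Theta/\tau,\label{eq:near}\\
|\Omega^2/\bar\Omega^2-1|\les\Theta\frac z\sigma+\int_\tau^\sigma\Theta(\tau')\frac{d\tau'}{\tau'},\label{eq:Omega}\\
\partial_vy=\frac{y^2}{r^2}-\frac{2m}r+O(\beta\tau^{-2}),\qquad\partial_v\log|\nu|=\frac{2Q_\Gamma y}{r^3}+\frac{2m}{r^2}+O(\beta/\tau).\label{eq:Ric}
\end{gather}
In the far region,
\begin{equation}\label{eq:far}
|\Omega^2/\bar\Omega^2-1|+|\log\gamma|+|Q-M|+|\varpi-M|+|b|\les\Theta_\far/\tau,\qquad|r-\bar r|\les\int_\tau^\sigma\Theta_\far(\tau')\frac{d\tau'}{\tau'}.
\end{equation}
Finally,
\begin{equation}\label{eq:Sest}
|S|\les\frac{\ve w}{z\sigma}\begin{cases}\Theta(\sigma)(\sigma/\tau)^\eta&u\ge v\\\Theta_\far(\tau)&u\le v\end{cases}.
\end{equation}
\end{prop}

The rest of this section contains the proof. By continuity in $T$, we may assume in addition that \eqref{eq:psi} holds with a large constant $B$, that $\kappa\ge1/2$ and $r\ge r_0/2$ in the near region, and that $N_1(\Lambda)/2\le\lambda\le2$ in the far region. We will improve each of these assumptions. During the proof, $\beta$ stands for $B^2\ve_*\tau^{-\eta}$, which is small, and implicit constants do not depend on $B$.

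Our choice of $\ve_*$ ensures that $B^2\ve^2\tau^{1-2h}\les\beta$, and that $B^2\ve^2\log(2\tau)\les\beta$ when $h=1/2$. Evaluating \eqref{eq:Q} and \eqref{eq:mass} on $\Gamma$ gives
\begin{equation}\label{eq:Gam}
|Q_\Gamma'|+|m'|\les B^2\ve^2\tau^{-4h}\les\beta\tau^{-2},\qquad|Q_\Gamma-M|\les\beta/\tau.
\end{equation}
In particular, $m$, $Q_\Gamma-1$, and $M-1$ are small.

\subsection{The geometry of the near region}

\textsc{Ingoing cones:} By \eqref{eq:Ray} we have $\kappa\le1$, so \eqref{eq:B1} gives $|\nu|\sim z^{-2}$. Hence $|D_u\phi|\les B\ve\tau^{-2h}\zeta^{h+1}z^{-2}$. At fixed $\tau$, the integral $\int_1^z\zeta^pz^{-2}dz$ is $O(\zeta^{p-1})$ for $p>1$ and $O(\log2\tau)$ for $p=1$. Integrating \eqref{eq:Ray} and \eqref{eq:Q} from $\Gamma$, we obtain
\[
|\log\kappa|\les B^2\ve^2\tau^{-4h}\zeta^{2h+1}\les\beta\zeta^2\tau^{-2},\qquad|Q-Q_\Gamma|\les B^2\ve^2\tau^{-4h}\zeta^{2h}\les\beta/\tau.
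\]
This improves the assumption on $\kappa$. Integrating once more gives
\begin{equation}\label{eq:ints}
\int_v^u|\nu|\Big(|Q-Q_\Gamma|+\frac{|\kappa-1|}z\Big)du'\les\beta\tau^{-2},\qquad\int_v^u|\nu||\kappa-1|\,du'\les\beta\zeta\tau^{-2}.
\end{equation}
The function $r-2\varpi_\Gamma+Q_\Gamma^2/r=y^2/r-2m$ equals $r\lambda$ on $\Gamma$, and its $u$-derivative is $\nu(1-Q_\Gamma^2/r^2)$. We compare this with \eqref{eq:r}. Since $|y(u',v)|\le|y(u,v)|+C/z(u',v)$ for $v\le u'\le u$, the bounds \eqref{eq:ints} give
\begin{equation}\label{eq:lam}
\lambda=\frac{y^2}{r^2}-\frac{2m}r+O\big(\beta\tau^{-2}(1+\zeta|y|)\big).
\end{equation}
Thus $\lambda>0$ wherever $r\le r_0$. As $r\ge r_0$ initially, we conclude that $r\ge r_0$.

\textsc{A first bound for $y$:} By \eqref{eq:B2}, \eqref{eq:Gam}, and \eqref{eq:lam}, we have $\partial_vy\ge cy^2-C\tau^{-2}$ on each ray $\{u\}\times[1,u]$, and $y$ is bounded at both ends. Let $C'$ be large. Then $y$ starts above $-C'/\tau$ and cannot cross it. If $y$ reached $C'(z^{-1}+\tau^{-1})$, it would stay above this function up to $\Gamma$, which is impossible. Hence $|y|\les\zeta^{-1}$, and the error in \eqref{eq:lam} is $O(\beta\tau^{-2})$.

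This proves $|\lambda|\les\zeta^{-2}$ and the first equation in \eqref{eq:Ric}. The second follows from $r\partial_v\log|\nu|=\kappa(1-Q^2/r^2)-\lambda$. From $2\varpi=r+Q^2/r-r\lambda/\kappa$ we also get $|\varpi-\varpi_\Gamma|\les\beta/\tau$.

\textsc{Comparison with the background:} Let $\bar y\doteq\bar r-M$ and $n(y)\doteq y^2/(y+M)^2$. Then $\partial_v\bar y=n(\bar y)$ and $\partial_v\log|\bar\nu|=n'(\bar y)$. By \eqref{eq:Ric} and \eqref{eq:Gam},
\begin{equation}\label{eq:cmp}
\partial_v(y-\bar y)=\tilde n\,(y-\bar y)+O(\Theta\tau^{-2}+\beta\tau^{-1}\zeta^{-2}),\qquad\partial_v\log|\nu|=n'(y)+O(\Theta/\tau),
\end{equation}
where $\tilde n$ is the difference quotient of $n$. By the trapezoid rule, $\tilde n=\frac12(n'(y)+n'(\bar y))+O(\zeta^{-2})$. Both $\zeta^{-2}$ and $\Theta/\tau$ have bounded integrals along the ray. For $v\le v'\le u$ we therefore have
\[
\exp\Big(-\int_v^{v'}\tilde n\Big)\sim\Big(\frac{\nu\bar\nu(u,v)}{\nu\bar\nu(u,v')}\Big)^{1/2}\les1.
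\]
This step uses \eqref{eq:B1} and needs no smallness of $\theta$. We integrate \eqref{eq:cmp} backwards from $\Gamma$, where $|y-\bar y|+|\log(\nu/\bar\nu)|\les\Theta(u)/u$. The first equation gives $|y-\bar y|\les\Theta/\tau$, and hence $|r-\bar r|\les\Theta/\tau$. The second then gives
\[
|\log(\nu/\bar\nu)|\les\frac\Theta\tau+\int_\tau^\sigma\Theta(\tau')\frac{d\tau'}{\tau'}.
\]
Since $\Omega^2=-4\kappa\nu$ and $1/\tau\le\zeta/\tau=z/\sigma$, this proves \eqref{eq:Omega}. Finally, $F_{uv}=-2\kappa\nu Q/r^2$, so by \eqref{eq:ints},
\[
\frac{b_v}\e=2M\Big(\frac1r-\frac1{\bar r}\Big)-\int_v^u\frac{2\nu}{r^2}(\kappa Q-M)\,du'=O(\Theta/\tau).
\]
This completes the proof of \eqref{eq:near}.

\subsection{The geometry of the far region}

Here $r\sim z$ and $|D_v\phi|\les B\ve wz^{-2}$. Integrating \eqref{eq:Ray}--\eqref{eq:mass} in $v$ from $\Gamma$ gives
\[
|\log\gamma|+|Q-Q_\Gamma|+|\varpi-\varpi_\Gamma|\les B^2\ve^2\tau^{-2h}\les\beta/\tau.
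\]
Therefore $|Q-M|+|\varpi-M|\les e_\far\doteq|m|+\beta/\tau$. This quantity is small, and it is at most $\Theta_\far/\tau$. From $\nu=-\gamma(1-\mu)$ and \eqref{eq:r}, we find
\[
\frac\nu{N_M(r)}=-1+O(e_\far),\qquad\partial_u\log\frac\lambda{N_M(r)}=O(e_\far z^{-2}).
\]
We integrate backwards in $u$ from $\Gamma$, noting that $\Theta_\far/\tau$ is decreasing. The first equation gives the bound for $r-\bar r$, and hence $|r/\bar r-1|\les\Theta_\far/\tau$. The second shows that $\lambda/N_M(r)-1$ is small and $O(\Theta_\far/\tau)$. This improves the assumption on $\lambda$ and bounds $\Omega^2=4\gamma\lambda$. It follows that $|F_{uv}-\bar F_{uv}|\les z^{-2}\Theta_\far/\tau$, which bounds $b$. We have proved \eqref{eq:far}.

\subsection{The scalar field}

Let $\mathcal A(\sigma)\doteq\ve+\sup_{\D_\sigma}|\psi|/w$. The estimates above give $|\V|\les z^{-2}$, and $|D_\flat\psi|\les\ve\sigma^{-2}$ on the initial cones. By Lemma \ref{lem:transport}, $|D_\flat\psi|\les\mathcal A(\sigma)w\zeta z^{-2}$.

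The right-hand side of \eqref{eq:Omega} is $O(\Theta(\sigma)(\sigma/\tau)^\eta z/\sigma)$. In the near region, we therefore have
\[
|\V-\bar\V|+|b|\zeta z^{-2}\les\frac{\Theta(\sigma)}{z\sigma}\Big(\frac\sigma\tau\Big)^\eta.
\]
In the far region, the left-hand side is $O(\Theta_\far(\tau)/(z\sigma))$, which is a stronger bound. This proves \eqref{eq:Sest} with $\mathcal A(\sigma)$ in place of $\ve$. Proposition \ref{prop:lin}, with $E=C\ve\sigma^{h-1}+C\Theta\mathcal A$, now gives
\[
\frac{|\psi|}w\les\ve+\int_1^\sigma H(\tau,\sigma')\Theta(\sigma')\mathcal A(\sigma')\frac{d\sigma'}{\sigma'}.
\]
The range $|\sigma'-\tau|\le\delta\tau$ contributes $O(\delta^{(1-h)/2}\mathcal A(\sigma))$, which we absorb by taking $\delta$ small depending on $K$. Elsewhere $H$ is bounded. Hence $\mathcal A(\sigma)\les\ve+\int_1^\sigma\Theta\mathcal A\,d\sigma'/\sigma'$, and Gr\"onwall's inequality gives $\mathcal A\les\ve$.

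By Lemma \ref{lem:transport}, \eqref{eq:psi} holds with a constant that is independent of $B$. Choosing $B$ larger than twice this constant completes the proof of Proposition \ref{prop:main}.\qed

\section{Completing the proof of the stability theorem}

In this section $\e<\sqrt3/4$, so that $4h>3+\eta$.

\begin{proof}[Proof of Theorem \ref{thm:stab}, parts 1 and 2]
\textsc{Shooting:} Take $K=1$ and $\theta=\ve\tau^{-\eta}$. For $|\alpha|\le\ve$, let $T(\alpha)$ be the supremum of the times $T$ for which the bootstrap assumptions hold on $\D_T$. Suppose that $T(\alpha)<\infty$. By Proposition \ref{prop:main}, up to this time $\Gamma$ is uniformly timelike, $r$ and $\Omega^2$ are bounded above and below, and $r(u,1)\ge1-C\ve>r_0$. By the extension principle, $\D_T$ exists for some $T>T(\alpha)$. Moreover, \eqref{eq:B1} holds with $C\ve$ in place of $1$. Thus equality holds in \eqref{eq:B2} at $T(\alpha)$.

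At any $\tau\le T(\alpha)$ where equality holds, \eqref{eq:flux} gives
\[
\frac d{d\tau}\big(\tau^{2+\eta}|m|\big)\ge\frac{2\ve}\tau-C\ve^2\tau^{2+\eta-4h}>0.
\]
So equality holds only at $T(\alpha)$, and the bound is crossed transversally there. By Cauchy stability, the two sets $\{\alpha:T(\alpha)<\infty,\ \pm m(T(\alpha))>0\}$ are open in $[-\ve,\ve]$. They are disjoint, and they contain $\pm\ve$ respectively, because $m(1)=\alpha$. By connectedness, there is an $\alpha$ with $T(\alpha)=\infty$.

\textsc{Convergence:} For this $\alpha$, \eqref{eq:flux} shows that $Q_\Gamma$ tends to a limit $M=1+O(\ve^2)$. Since $m\to0$, it also shows that $|m|\les\ve^2\tau^{-2-\eta}$. We apply Proposition \ref{prop:main} again with $\theta=C\ve^2\tau^{-\eta}$, and we let $T\to\infty$ at each fixed point. All its estimates then hold on $\D_\infty$, relative to the final mass, with $\Theta\les\ve^2\tau^{-\eta}$. This gives part 2.

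\textsc{Global structure:} On each outgoing cone in $\D_\infty$ we have $r\to\infty$. Since $\Omega^2\sim1$ in the far region, null infinity is complete. As $u\to\infty$, $r(u,1)$ decreases to a limit larger than $r_0$. By the extension principle, the whole outgoing cone of the limiting sphere lies in the development. We have $r\le\Lambda$ on and behind this cone, so it is the event horizon. In the regular coordinates $(-r(u,1),v)$, the lapse along it is $\lim_{u\to\infty}\Omega^2(u,v)/|\nu(u,1)|\sim1$. Hence it is future complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}, part 3]
Let $\Upsilon\doteq\e t-\int_0^x(a-\e)\,dx$. In the near region, $\partial_u(e^{i\Upsilon}\psi)=e^{i\Upsilon}D_u\psi$, so the limit $\Psi(v)\doteq\lim_{u\to\infty}e^{i\Upsilon}\psi$ exists. Apply \eqref{eq:Lap} to \eqref{eq:S} with $\omega=\e+i\ell$, divide by $f_-(x)$, and let $x\to-\infty$. Since $t=2v-x$ and $|f_-(x)|\sim e^{\ell x}$ in this limit, we obtain
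\[
\Big|\int_1^\infty e^{-2\ell v}\Psi\,dv\Big|\sim\frac1{|W|}\Big|\int f_+(x')e^{i\omega t'}d\s\Big|.
\]
By Lemma \ref{lem:thr} and the symmetry, $|W|\sim\ell^{1-h}$ and $|f_+(x')e^{i\omega t'}|\les z'^h$. By \eqref{eq:Sest} and \eqref{eq:slice}, $\iint z^h|S|\les\ve^3$. By dominated convergence, the last integral in the display tends to $\ve I_{\mathcal H}[\chi]+o(\ve)$ as $\ell\to0$. For small $\ve$, and then for all small $\ell$, we thus have
\begin{equation}\label{eq:low}
\Big|\int_1^\infty e^{-2\ell v}\Psi\,dv\Big|\ge c(\chi)\,\ve\ell^{h-1}.
\end{equation}

On the other hand, \eqref{eq:wave} reads
\[
\big(\partial_v+2i(a-\e)+ib_v\big)(e^{i\Upsilon}D_u\psi)=-\V e^{i\Upsilon}\psi.
\]
We multiply by $u^2$, integrate over $[1,v]$, and let $u\to\infty$. In this limit $a\to\e$ and $u^2\bar\V\to i\e M$. We also have $u^2|\V-\bar\V|+v|b_v|\les\ve^2v^{-\eta}$ and $u^2|\nu|\sim1$. Therefore
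\[
\Big|\int_1^v\Psi\,dv'\Big|\les|D_Y\psi|\big|_{\mathcal H^+}(v)+\ve+\ve^3v^{1-h-\eta}.
\]
If $D_Y\psi=o(v^{1-h})$ on $\mathcal H^+$, an integration by parts shows that the left-hand side of \eqref{eq:low} is $o(\ell^{h-1})$, a contradiction. The claim follows because $D_Y\psi=rD_Y\phi+\phi$ and $\mathrm{Ric}(Y,Y)=2|D_Y\phi|^2$.
\end{proof}

\begin{rk}\label{rk:time}
For $\e>\sqrt3/4$, the shooting argument still works on $[1,T]$ with $\theta=\delta(\tau/T)^\eta$ and $|\alpha|\le\theta(1)$, where $\delta$ is small and $T=c(\delta)\ve^{-2/(3-4h_0)}$. Indeed, the crossing is transversal because $\ve^2\tau^{3-4h}\ll\theta(\tau)$ on this interval. A tuned solution therefore stays close to the background up to time $T$, so the time scale in Theorem \ref{thm:instab} is sharp.
\end{rk}

\section{Completing the proof of the instability theorem}

In this section $\e>\sqrt3/4$, so that $4h<3-20\eta$, and $\chi$ is as in Theorem \ref{thm:instab}. The operator $\K\doteq\partial_t+i\e$ annihilates waves with the frequency of the horizon.

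\subsection{A lower bound for the linear tail}

\begin{lem}\label{lem:tail}
There are $L\ge2$ and $c_1,C_1>0$, depending on $\chi$, with the following property. For all large $Z$ and all $M$ close to $1$, the function $n_Z(v)\doteq\K\psi_\chi(v+Z,v)$ satisfies
\[
|n_Z(v)|\le C_1v^{-2h}\quad\text{for }v\ge1,\qquad\int_\tau^{L\tau}|n_Z|^2dv\ge c_1\tau^{1-4h}\quad\text{for }\tau\ge\tau_0(Z).
\]
\end{lem}
\begin{proof}
We have $2\K=\bar D_u+\bar D_v+2i(\e-a)$, and $|\e-a|\les z^{-1}$ in the near region. The upper bound thus follows from Proposition \ref{prop:lin} and Lemma \ref{lem:transport}.

For the lower bound, put $g(\omega)\doteq\int_1^\infty e^{2i\omega v}n_Z\,dv$. Integration by parts gives
\[
2e^{i\omega Z}g(\omega)=-i(\omega-\e)\hat\psi_\chi(\omega,-Z)-e^{i\omega(2+Z)}\psi_\chi(1+Z,1).
\]
We use \eqref{eq:Lap} at $\omega=i\ell$, noting that $t'=2+|x'|$ on the support of $\s_\chi$. By \eqref{eq:res}, $\hat\psi_\chi=O_Z(1)$. To differentiate in $\omega$, we use \eqref{eq:resdot} for $z'\le1/\ell$. For $z'\ge1/\ell$, we use \eqref{eq:res} and Cauchy's estimate on a disc of radius $\ell/2$. The result is
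\[
\partial_\omega\hat\psi_\chi(i\ell,-Z)=2JW^{-2}f_-(-Z)\int_{z'\le1/\ell}f_-(x')e^{-\ell t'}d\s_\chi+O_Z(\ell^{h-1}).
\]
For small $\ell$ and $|M-1|$, the integral is close to $I_\infty[\chi]\ne0$. At $\omega=0$, $|f_-(-Z)|$ has a positive limit as $Z\to\infty$. By Lemma \ref{lem:thr}, there is thus a $c>0$ independent of $Z$ such that
\[
c\ell^{2h-2}\le|\dot g(i\ell)|\le2\int_1^\infty ve^{-2\ell v}|n_Z|\,dv\qquad\text{for }\ell\le\ell_0(Z).
\]
If $L$ is large, the upper bound shows that the range $\ell v\notin[L^{-1/2},L^{1/2}]$ contributes at most $\frac c2\ell^{2h-2}$. We apply Cauchy--Schwarz to the remaining range and take $\ell=L^{-1/2}\tau^{-1}$.
\end{proof}

\subsection{The evolution of the mass excess}

Put $T_*\doteq\ve^{-2/(3-4h_0)}$ and $T_1\doteq NT_*$, with $N\ge1$. Suppose, for a contradiction, that $\D_{T_1}$ exists and that \eqref{eq:B1} holds on it. Let $\mathfrak B$ be the set of $T\in[1,T_1]$ such that
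\begin{equation}\label{eq:B3}
\tau^2|m(\tau)|\le\theta(\tau)\doteq K'(\tau/T)^\eta\qquad\text{for }1\le\tau\le T.
\end{equation}
We will choose the constants $N$, $K'$, and $c_*\in(0,\frac1{4L}]$ in this order, and $\ve_0$ last. From now on, implicit constants may depend on $K$, $N$, $K'$, and $c_*$, and $o(1)$ refers to the limit $\ve_0\to0$.

Proposition \ref{prop:main} applies to each $T\in\mathfrak B$. It gives $h-h_0=O(\ve^2)$, and therefore
\begin{equation}\label{eq:scale}
\ve^2\tau^{3-4h}=(1+o(1))(\tau/T_*)^{3-4h_0}\le2N\qquad\text{for }\tau\le T_1.
\end{equation}
The point of the next lemma is that the constants in its conclusion do not depend on $K'$.

\begin{lem}\label{lem:m}
Let $\ve_0$ be small, let $T\in\mathfrak B$, and let $\max(1,c_*T)\le\tau\le\tau'\le T$. Then
\begin{equation}\label{eq:m1}
-T^{-2}\le m(\tau')-m(\tau)\le T^{-2}+2C_1^2\ve^2\tau^{1-4h}.
\end{equation}
If $T=T_1$ and $\tau'=L\tau$, then also
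\begin{equation}\label{eq:m2}
m(L\tau)-m(\tau)\ge2c_1\ve^2\tau^{1-4h}-T^{-2}.
\end{equation}
\end{lem}
\begin{proof}
If $T\le c'T_*$ with $c'$ small, \eqref{eq:flux} gives $|m(\tau')-m(\tau)|\le T^{-2}$. We may thus assume that $T\ge c'T_*$, so that $T\to\infty$ as $\ve_0\to0$. We claim that for each fixed $Z\ge1$,
\begin{equation}\label{eq:law}
m(\tau')-m(\tau)=2\ve^2\int_\tau^{\tau'}|n_Z|^2dv+\big(O(Z^{h-1})+o(1)\big)T^{-2},
\end{equation}
where the constant in $O(Z^{h-1})$ does not depend on $Z$. The lemma follows from \eqref{eq:law} and Lemma \ref{lem:tail} by taking $Z$ large and then $\ve_0$ small.

\textsc{The flux through $\{u=v+Z\}$:} By \eqref{eq:mass},
\[
(\partial_u+\partial_v)(\varpi-Q)=\frac{r^2}{2\kappa}|D_v\phi|^2+\frac{(1-\mu)r^2}{2\nu}|D_u\phi|^2-\Big(1-\frac Qr\Big)(\partial_u+\partial_v)Q.
\]
On this line, for $v\ge c_*T$, Proposition \ref{prop:main} gives
\begin{gather*}
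|\psi|\les\ve v^{-2h}Z^h,\qquad|D_u\psi|\les\ve v^{-2h}Z^{h-1},\qquad|D_v\psi|\les\ve v^{-2h},\\
|1-Q/r|+|a-\e|+|b|\les Z^{-1},\qquad|\lambda|+|1-\mu|\les|\nu|\sim Z^{-2},\qquad\kappa=1+o(1).
\end{gather*}
Hence $rD_v\phi=2\K\psi+O(\ve v^{-2h}Z^{h-1})$, and
\[
(\partial_u+\partial_v)(\varpi-Q)=2|\K\psi|^2+\big(O(Z^{h-1})+o(1)\big)\ve^2v^{-4h}.
\]
Between this line and $\Gamma$, and over time intervals of length $Z$, the quantity $\varpi-Q$ changes by $O_Z(\ve^2T^{-4h})=o(T^{-2})$. By \eqref{eq:scale}, $\ve n_Z$ is $O(T^{-1})$ in $L^2([c_*T,T])$. To prove \eqref{eq:law}, it thus suffices to show that
\begin{equation}\label{eq:goal}
\big\|\K(\psi-\ve\psi_\chi)(v+Z,v)\big\|_{L^2([c_*T,T-Z])}=o(T^{-1}).
\end{equation}
Write $\psi-\ve\psi_\chi=\psi_1+\psi_2$. Here $\psi_2$ is the forward solution of $\bar P\psi_2=S_2$, where $S_2$ equals $S$ on the part of the near region with $T^{1-\eta}\le\sigma\le T$, and $S_2=0$ elsewhere.

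\textsc{Estimate for $\psi_1$:} For $\sigma\le T^{1-\eta}$ we have $\theta(\sigma)\le K'T^{-\eta^2}$. In the far region, $\Theta_\far=o(1)\tau^{-\eta}$. Next, $\psi_1(1,1)=0$, and $\bar D_\flat\psi_1$ is $O(\ve\sigma^{-2})$ on the initial cones. On bounded parts of these cones it is $o(\ve)$, since $r$ and its tangential derivative converge to their background values by \eqref{eq:near}, \eqref{eq:Omega}, and \eqref{eq:far}.

By \eqref{eq:Sest}, Proposition \ref{prop:lin} therefore applies to $\psi_1$ with $\sup E+\int E\,d\sigma/\sigma=o(\ve)$. Hence $|\psi_1|=o(\ve)w$. We integrate along characteristics as in Lemma \ref{lem:transport}, using \eqref{eq:slice} for the source. This gives $|\K\psi_1|=o(\ve)v^{-2h}$ on the line. By \eqref{eq:scale}, the contribution of $\psi_1$ to \eqref{eq:goal} is $o(T^{-1})$.

\textsc{Estimate for $\psi_2$:} The source $S_2$ is supported in $\{x\le0\}$. By \eqref{eq:Lap}, \eqref{eq:resK}, Plancherel's theorem, and Minkowski's inequality,
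\[
\|\K\psi_2(\cdot,-Z)\|_{L^2_t}\les\int_{-T}^0\|S_2(\cdot,x')\|_{L^2_t}\,dx'.
\]
By \eqref{eq:Sest}, $|S_2|\les\ve T^{-1-h+3\eta}\tau^{-h-\eta}z^{h-1}$. Since $\tau^{-h-\eta}$ is square integrable, the right-hand side is $O(\ve T^{-1+3\eta})$. This is $o(T^{-1})$ because $6\eta<3-4h_0$. We have proved \eqref{eq:goal}.
\end{proof}

We now show that a metric comparable to the extremal one forces $\tau^2|m|$ to be bounded.

\begin{lem}\label{lem:rigid}
There is a constant $C_2$, depending on $K$ but not on $N$, $K'$, or $c_*$, with the following property. If $\ve_0$ is small, $T\in\mathfrak B$, $T\ge4L$, and $\frac T{2L}\le\tau\le\frac T2$, then $|m(\tau)|\le C_2\tau^{-2}$.
\end{lem}
\begin{proof}
In this proof, $c$ and $C$ depend only on $r_0$ and $\Lambda$. For $v\in[\tau/2,2\tau]$, the two errors in \eqref{eq:Ric} are $o(\tau^{-2})$ and $o(\tau^{-1})$.

Suppose that $m(\tau)\le-C_2\tau^{-2}$. By \eqref{eq:m1}, $m\le-(C_2-1)\tau^{-2}$ on $[\tau/2,\tau]$. Along the ray $u=\tau$, \eqref{eq:Ric} gives $\partial_vy\ge c(y^2+C_2\tau^{-2})$ on this interval. So $\arctan(\tau y/\sqrt{C_2})$ increases by at least $c\sqrt{C_2}/2$. This is impossible for large $C_2$.

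Suppose that $m(\tau)\ge C_2\tau^{-2}$. By \eqref{eq:m1}, $m\ge(C_2-1)\tau^{-2}$ on $[\tau,2\tau]$. Consider the ray $u=2\tau$ over this interval, and put $y_1\doteq c\sqrt{C_2}/\tau$ with $c$ small. By \eqref{eq:Ric}, $\partial_vy<0$ wherever $y=y_1$. At $v=2\tau$ we have $y=\Lambda-Q_\Gamma>y_1$, because $y_1^2\le Cm(\tau)=o(1)$. Hence $y>y_1$ on the whole interval. By the second equation in \eqref{eq:Ric}, $\log|\nu|$ increases by at least $c\sqrt{C_2}$ between $v=\tau$ and $v=3\tau/2$. By \eqref{eq:B1}, this increase is at most $2K+C$. This too is impossible for large $C_2$.
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Theorem \ref{thm:instab}]
Choose $N$ such that $c_1(N/2L)^{3-4h_0}>2C_2+1$, and set
\[
K'\doteq2(4C_2+1+16C_1^2N).
\]
The set $\mathfrak B$ is closed and contains $1$. To see that it is open, we improve \eqref{eq:B3} by a factor of two for each $T\in\mathfrak B$. If $T\le4L$, this is immediate, since $m=o(1)$ by \eqref{eq:flux}.

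Let $T\ge4L$. Lemma \ref{lem:rigid} gives $|m(T/2)|\le4C_2T^{-2}$. For $c_*T\le\tau\le T$, we compare $m(\tau)$ with $m(T/2)$ using \eqref{eq:m1} and \eqref{eq:scale}, and find
\[
\tau^2|m(\tau)|\le(4C_2+1)(\tau/T)^2+16C_1^2N(\tau/T)^{3-4h}\le\tfrac12K'(\tau/T)^\eta.
\]
For $\tau\le c_*T$, we use \eqref{eq:flux} instead, and find
\[
\tau^2|m(\tau)|\le4C_2(\tau/T)^2+C(K,K')N(\tau/T)^{3-4h}.
\]
Since $3-4h>2\eta$, we can choose $c_*$ so small that this is also at most $\frac12K'(\tau/T)^\eta$. Hence $\mathfrak B=[1,T_1]$.

Now take $T=T_1$ and $\tau=T_1/(2L)$. Combining Lemma \ref{lem:rigid}, \eqref{eq:m2}, and \eqref{eq:scale}, we obtain
\[
2C_2\ge\tau^2\big(m(L\tau)-m(\tau)\big)\ge(2+o(1))\,c_1(N/2L)^{3-4h_0}-1.
\]
For small $\ve_0$, this contradicts the choice of $N$.
\end{proof}

\end{document}
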